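# The Chow motive of a hyperkähler variety of generalized Kummer type is abelian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the rational Chow motive of every projective hyperkähler variety of generalized Kummer type is generated by the motive of its intermediate Jacobian. In particular, it is finite-dimensional in the sense of Kimura and O'Sullivan. The same argument shows that every projective K3 surface of Picard number at least 17 has abelian Chow motive. The proof applies the Lefschetz fixed point formula to a deformation of an equivariant Fourier–Mukai complex.

## 1. Introduction

A rational Chow motive is *abelian* if it is a direct summand of a finite sum of Tate twists of motives of abelian varieties. Abelian motives are finite-dimensional [Ki]. The Chow motive of every projective hyperkähler variety is conjectured to be abelian, and more precisely to be generated by that of its Kuga–Satake variety. This is the strongest form of [FF1, Conjecture 13.1].

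### Previous results

For varieties of generalized Kummer type, the following was known.

* The André motive is abelian, by Soldatenkov [So] and Floccari–Fu–Zhang [FFZ].
* The conjecture holds for homological motives, and the Hodge conjecture holds for all powers. This is due to Floccari–Fu [FF2] in dimensions divisible by four and to Wen–Wen [WW] in the remaining dimensions; see also [FF3].
* The Chow motive is abelian in special cases, notably for Beauville's generalized Kummer varieties themselves (see [FTV]). I know of no earlier case with Picard number one.
* Bloch's conjecture for symplectic birational automorphisms holds for the varieties arising from moduli spaces on twisted abelian surfaces, by Chen–Li–Zhang [CLZ].

The homological results do not control Chow groups, since they do not exclude a summand of the Chow motive with zero cohomology.

For K3 surfaces, the Chow motive was known to be abelian for Kummer surfaces, in Picard numbers 19 and 20 [Ped], and in various special families, such as those of [BL] and [Gu]. Floccari–Fu [FF1] proved it for infinitely many four-dimensional families of generic Picard number 16. The generic rational transcendental forms of their families have the shape $\mathbb U^2\oplus\langle-1,-m\rangle$, where $\mathbb U$ is the hyperbolic plane.

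### New results

**Theorem A.** *Let $X$ be a projective hyperkähler variety of generalized Kummer type, of dimension $2n-2\ge4$. Let $J$ be its third intermediate Jacobian, an abelian fourfold. Then the rational Chow motive $\mathfrak h(X)$ is a direct summand of a finite sum of Tate twists of $\mathfrak h(J^{n-1})$.*

The Kuga–Satake variety of $X$ is isogenous to a power of $J$ [OG, Ma2]. Theorem A therefore proves the conjecture for this entire deformation type.

**Theorem B.** *Let $Y$ be a complex projective K3 surface whose rational transcendental lattice embeds isometrically in $(\mathbb U^2\oplus\langle-m_1,-m_2\rangle)_{\mathbb Q}$ for some positive integers $m_1,m_2$. Then $\mathfrak h(Y)$ is abelian. This applies to every projective K3 surface of Picard number at least 17.*

**Corollary C.** *Let $X$ and $X'$ be projective varieties of generalized Kummer type.*

1. *The motive $\mathfrak h(X)$ is finite-dimensional and has a Chow–Künneth decomposition.*
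2. *If $H^k(X,\mathbb Q)\cong H^k(X',\mathbb Q)$ as Hodge structures for all $k$, then $\mathfrak h(X)\cong\mathfrak h(X')$. In particular, $D^b(X)\simeq D^b(X')$ implies $\mathfrak h(X)\cong\mathfrak h(X')$, as conjectured by Orlov.*
3. *Every symplectic automorphism of $X$ of finite order acts trivially on $\mathrm{CH}_0(X)$.*

### Method

The starting point is Oprea's study of Verlinde bundles [Op]. He considers the complex on $A\times\widehat A$ with fibres $R\Gamma(t_a^*E\otimes y\otimes F)$, and computes its determinant [Op, §2.3]. He then decomposes spaces of theta functions under a finite group by computing traces on fixed loci with the Lefschetz–Riemann–Roch formula [Op, §3.3].

We form the same complex on the abelian variety underlying a generalized Kummer variety $K$, with $E$ and $F$ varying in families parametrized by $K$. We keep the whole complex and show that it deforms to every projective deformation of $K$. We then take its Lefschetz traces in Chow groups. The fixed loci are abelian varieties, and the trace formula factors the diagonal through them.

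The combination of spin symmetry with equivariant semiregularity is borrowed from Markman's work on Weil classes [Ma3]; see also [Per]. The noncommutative abelian surfaces of Bayer–Perry–Pertusi–Zhao, described in [Pt], motivated the deformation but are not used. Nor do we use [FF2, FF3, WW].

## 2. Conventions and quoted results

Chow groups and cohomology have rational coefficients unless stated otherwise. Functors are derived, and $v(E)=\mathrm{ch}(E)\sqrt{\mathrm{td}}$. We write $I_Y$ for the operator acting on $H^{p,q}(Y)$ by $i(p-q)$.

A self-correspondence of $X$ *factors through* $B$ if it is a linear combination of composites of cycles on $X\times B$ and $B\times X$. For a rational correspondence, it suffices to check this with complex coefficients. If $\Delta_X$ factors through $B$, then taking homogeneous components exhibits $\mathfrak h(X)$ as a summand of a finite sum of Tate twists of $\mathfrak h(B)$.

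Fix an abelian surface $A$ and an integer $n\ge2$. Let $L\subset\mathbb Z^n$ be the lattice of vectors with sum zero, and put
$$d=2n-2,\qquad W=\mathfrak S_n,\qquad N=A\otimes L,\qquad B=N\times\widehat N .$$
Let $K\to N/W$ be the generalized Kummer resolution. For $n=2$ it is the Kummer surface.

The involution $\iota=-1$ acts on $N$, $B$ and $K$, and it acts trivially on $H^2(K)$. Put $G=W\times\langle\iota\rangle$, with $W$ acting trivially on $K$. The rigidified Poincaré bundle $\mathcal P$ on $B$ is $G$-equivariant. Put $\varpi=c_1(\mathcal P)$.

We use the following results.

**(F1) McKay correspondence** [BKR, Hai, Me]. There is an equivalence $\Psi_0:D^b(K)\to D^b_W(N)$ whose kernel is $G$-equivariant and supported on $K\times_{N/W}N$.

**(F2) Hochschild cohomology** [Ca, BF, CRV, Hua]. Let $Y$ be smooth and projective of dimension $m$, with trivial canonical bundle. The modified Hochschild–Kostant–Rosenberg isomorphism identifies the algebra $HH^*(Y)$ with $HT^*(Y)=\bigoplus H^p(\wedge^qT_Y)$. This is a Frobenius algebra with top degree $2m$. Under contraction, $H^*(Y,\mathbb C)$ is a free module over it, generated by the volume form.

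For $E\in D^b(Y)$, let $\chi_E:HH^*(Y)\to\mathrm{Ext}^*(E,E)$ be the characteristic homomorphism. It is compatible with external products and Fourier–Mukai equivalences. Let
$$\sigma_E:\mathrm{Ext}^2(E,E)\to\bigoplus_qH^{q+2}(\Omega_Y^q)$$
be the semiregularity map. Its components are nonzero multiples of $e\mapsto\mathrm{Tr}(e\circ\mathrm{at}_E^q)$.

* **(a)** If $\xi\in HH^2(Y)$ and $\chi_E(\xi)=0$, then $\xi$ annihilates $v(E)$.
* **(b)** The image of $\chi_E$ consists of contractions of polyvector classes with powers of $\mathrm{at}_E$. Hence $\sigma_E(e)=0$ implies $\mathrm{Tr}(e\circ\chi_E(\xi))=0$ for every $\xi\in HH^{m-2}(Y)$.

**(F3) The Looijenga–Lunts–Verbitsky algebra** [LL, Ve, Ta]. The Lefschetz $\mathfrak{sl}_2$-triples generate a Lie algebra $\mathfrak g\subset\mathrm{End}\,H^*(K)$ isomorphic to $\mathfrak{so}(\widetilde H)$. Here
$$\widetilde H=\mathbb Q\alpha\oplus H^2(K)\oplus\mathbb Q\beta,$$
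where $\alpha,\beta$ are isotropic, orthogonal to $H^2(K)$, and $(\alpha,\beta)=-1$. Cup product with $x\in H^2(K)$ corresponds to the operator $\alpha\mapsto x$, $y\mapsto(x,y)\beta$, $\beta\mapsto0$.

The subalgebra $\mathfrak{so}(H^2(K))$ acts by derivations and kills $\mathrm{td}(K)$ and the top cohomology. Its real form contains $I_X$ for every deformation $X$ of $K$. Contraction identifies $HT^2(K)$ with the $(-2i)$-eigenspace of $\mathrm{ad}\,I_K$ on $\mathfrak g_{\mathbb C}$.

**(F4) Semiregularity** [Pr, first theorem of the introduction]. Let $\mathcal Z$ be a smooth Artin stack over a local Artinian $\mathbb C$-algebra, and let $\mathfrak a$ be a square-zero ideal of that algebra. Let $E$ be a perfect complex on the reduction of $\mathcal Z$ modulo $\mathfrak a$. If the horizontal lift of $\mathrm{ch}_p(E)$ lies in $F^p$, then the obstruction to lifting $E$ is killed by
$$\mathrm{Ext}^2(E,E\otimes\mathfrak a)\xrightarrow{\sigma}H^{p+1}(\mathfrak a\,\Omega^{p-1})\to\mathbb H^{2p}(\Omega^{<p}).$$

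**(F5) Algebraization** [Lim, Theorem 1.4]. On a proper algebraic stack over $\mathbb C[[t]]$, every compatible system of perfect complexes modulo the powers of $t$ comes from a perfect complex.

## 3. The complex

Call an equivalence $\Psi:D^b(K)\to D^b_W(N)$ *admissible* if it has a $G$-equivariant kernel $U$ on $K\times N$. Fix such an equivalence. Let
$$f:H^*(K)\to H^*(N),\qquad f^\dagger:H^*(N)\to H^*(K)$$
be induced by the adjoint functors $\mathrm{Res}\circ\Psi$ and $\Psi^{-1}\circ\mathrm{Ind}$. Their kernels are $U$ and $U^\vee[d]$.

These maps preserve $p-q$ and are adjoint for the Mukai pairings. They satisfy $ff^\dagger=\sum_{g\in W}g^*$. Since $W$ preserves the volume form of $N$,
$$f\text{ and }f^\dagger\text{ are isomorphisms on }H^{d,0}\text{ and on }H^{0,d}.\tag{1}$$

Use coordinates $(x_1,x_2,a,y,z)$ on $K\times K\times N\times\widehat N\times N$, and let $\pi$ forget $z$. Define
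$$P=\pi_*\big(U(x_1,z+a)\otimes\mathcal P(z,y)\otimes U^\vee(x_2,z)\big)[d]\ \in D^b_G(K\times K\times B),$$
$$Q=P|_{K\times K\times\{0\}}.$$

For a representation $\rho$ of $W$, the complex $(Q\otimes\rho)^W$ is the kernel of $\Psi^{-1}\circ(\rho\otimes-)\circ\Psi$. In particular,
$$Q^W\cong\mathcal O_\Delta.\tag{2}$$

Let $\Theta:D^b(N\times N)\to D^b(B)$ be the shear $(a,z)\mapsto(z+a,z)$ followed by Mukai's transform in $z$. This is Orlov's equivalence, and its kernel is $G$-equivariant. By definition,
$$P=(\mathrm{id}_{K\times K}\times\Theta)(U\boxtimes U^\vee)[d].\tag{3}$$

The equivalence $\Theta$ preserves relative Hom complexes. Pushing forward along $\mathrm{pr}:K^4\times B\to K^4$ and using the Künneth formula therefore gives a $G$-equivariant isomorphism
$$\mathrm{pr}_*(P_{12}\otimes P_{34}^\vee)\cong Q_{13}\otimes Q_{42}[-2d].\tag{4}$$
Subscripts indicate factors of $K^4$.

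**Lemma 1.** *The map $\sigma_P$ is injective on $\mathrm{Ext}^2(P,P)^W$.*

*Proof.* Put $E^*=\mathrm{Ext}^*_{K\times N}(U,U)$. Since $\Psi$ is an equivalence, $\chi_U$ maps $HH^*(K)$ isomorphically onto $(E^*)^W$.

Transport the first factor of $K\times N$ by $\Psi$. Then $U$ becomes the kernel of the forgetful functor, which is induced from $\mathcal O_\Delta$. Adjunction gives
$$E^*=\bigoplus_{g\in W}\mathrm{Ext}^*_{N\times N}(\mathcal O_\Delta,\mathcal O_{\Gamma_g}),$$
where $\Gamma_g$ is the graph of $g$. The summand $g=1$ is the isomorphic image of $HH^*(N)$. For $g\ne1$, the summand vanishes in degrees below $\mathrm{codim}\,N^g\ge2$.

Thus $E^{<0}=0$, $E^0=\mathbb C$ and $E^1=HH^1(N)$. By Serre duality, $E^{2d}=\mathbb C$ and $E^{>2d}=0$. The same statements hold for $E'^*=\mathrm{Ext}^*(U^\vee,U^\vee)$, because $U^\vee$ is also the kernel of an admissible equivalence.

By (3), $\mathrm{Ext}^*(P,P)=E^*\otimes E'^*$, and the image of $\chi_P$ is $\mathrm{im}\,\chi_U\otimes\mathrm{im}\,\chi_{U^\vee}$. Write a nonzero invariant class of degree two as
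$$e=e_1\otimes1+e_2+1\otimes e_3,\qquad e_1,e_3\in HH^2(K),\quad e_2\in HH^1(N)^{\otimes2}.$$
We find an element of $\mathrm{im}\,\chi_P$ whose product with $e$ is nonzero in top degree, using the Frobenius property.

* If $e_1\ne0$, multiply by a suitable element of $HH^{2d-2}(K)\otimes HH^{2d}(K)$. The other two terms are killed for degree reasons.
* The case $e_3\ne0$ is symmetric.
* If $e=e_2$, multiply by a suitable element of $HH^{2d-1}(N)^{\otimes2}$.

Since $P$ is simple, the trace is an isomorphism on its top Ext group. Now (F2b) gives $\sigma_P(e)\ne0$. ∎

**Lemma 2.** *We have $\mathrm{Ext}^1(Q\boxtimes Q,Q\boxtimes Q)^G=0$.*

*Proof.* Under $D^b(K\times K)\simeq D^b_{W\times W}(N\times N)$, the complex $Q$ corresponds to $\mathrm{Ind}_1^{W\times W}\mathcal O_\Delta$, compatibly with $\iota$. Hence
$$\mathrm{Ext}^*(Q,Q)=\bigoplus_{g,h\in W}\mathrm{Ext}^*(\mathcal O_\Delta,(g,h)^*\mathcal O_\Delta).$$
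In degrees at most one, only the terms $g=h$ contribute, and each is a copy of $HH^*(N)$. So the negative Ext groups vanish, and $\iota$ acts by $+1$ in degree zero and by $-1$ in degree one. The Künneth formula finishes the proof. ∎

Suppose that an automorphism $g$ of finite order acts on a complex, covering the identity of the underlying space. Its trace is the sum of the classes of the eigensummands, weighted by the eigenvalues. It lies in $K_0\otimes\mathbb C$ and is multiplicative under tensor products. Put
$$k_g=v(\mathrm{Tr}(g\mid Q))\in H^*(K\times K),\qquad g\in W.$$

Let $z_g$ be the order of the centralizer of $g$. Let $\theta_g=\sum_\rho\mathrm{tr}\rho(g)\,[\rho^\vee]$, summed over the irreducible representations of $W$. This is a self-dual virtual representation. Its character is $z_g$ on the conjugacy class of $g$ and zero elsewhere. The correspondence $k_g$ represents multiplication by $\theta_g$, transported by $\Psi$. Therefore
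$$k_g\circ k_g=z_gk_g,\qquad k_1=f^\dagger f,\qquad k_gf^\dagger=0\quad(g\ne1).\tag{5}$$

Call $\Psi$ *nondegenerate* if $k_g(\mathrm{pt})\ne0$ and $k_g^t(\mathrm{pt})\ne0$ for every $g\in W$.

## 4. Factoring the diagonal on a deformation

For $b\in\mathrm{NS}(K)_{\mathbb Q}$, let $b_1,b_2$ be its pullbacks from the two copies of $K$. Put
$$\kappa_b=\exp(b_1-b_2+\varpi/2)\,\mathrm{ch}(P)\in H^*(K\times K\times B).$$

**Proposition 3.** *Let $\Psi$ be admissible and nondegenerate. Let $S$ be a smooth connected algebraic curve with a point $0$. Suppose that:*

* *$\mathcal X\to S$ is smooth and projective with $X_0=K$, and $\iota$ extends over the completed local ring at $0$;*
* *$\mathcal B\to S$ is an abelian scheme with a $W$-action, and $B_0=B$ equivariantly;*
* *for some $b$, the class $\kappa_b$ remains a sum of Hodge classes on $X_s\times X_s\times B_s$ for all $s$ near $0$.*

*Then $\Delta_{X_s}$ factors through $B_s$ in Chow groups, for every $s\in S$.*

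*Proof.* Put $R=\widehat{\mathcal O}_{S,0}\cong\mathbb C[[t]]$.

**Step 1: deforming $P$.** Choose an $\iota$-linearized line bundle on $K$ with first Chern class $rb$, for some $r>0$. By proper base change, its gerbe of $r$-th roots extends to a $\mu_r$-gerbe over $[\mathcal X_R/\langle\iota\rangle]$. Likewise, the gerbe of square roots of $\mathcal P$ extends to a $\mu_2$-gerbe over $[\mathcal B_R/G]$. Its trivialization along the zero section also extends.

Regard these as $G$-equivariant gerbes $\mathfrak X\to\mathcal X_R$ and $\mathfrak B\to\mathcal B_R$, with $W$ acting trivially on $\mathfrak X$. The stack
$$\mathcal Z=[(\mathfrak X\times_R\mathfrak X\times_R\mathfrak B)/G]$$
is smooth and proper over $R$. On its closed fibre consider
$$P'=P\otimes\tau_1\otimes\tau_2^{-1}\otimes\mathcal P^{1/2},$$
where $\tau$ and $\mathcal P^{1/2}$ are the tautological roots.

We have $\mathrm{ch}(P')=\kappa_b$ and $\mathrm{Ext}^2(P',P')=\mathrm{Ext}^2(P,P)^G$. Twisting by a line bundle multiplies the semiregularity map by an invertible exponential. Hence $\sigma_{P'}$ is injective by Lemma 1.

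The Hodge and de Rham cohomology groups of $\mathcal Z$ are the $G$-invariants of those of $\mathcal X_R\times_R\mathcal X_R\times_R\mathcal B_R$. They are free, commute with base change, and satisfy Hodge–de Rham degeneration. Thus the second arrow in (F4) is injective for each extension $R/t^{k+1}\to R/t^k$.

By (F4) and the hypothesis on $\kappa_b$, all successive obstructions vanish. By (F5), $P'$ extends to a perfect complex $\mathbf P$ on $\mathcal Z$. It has weights $(1,-1,1)$ for the three gerbes, since its other weight summands vanish on the closed fibre. Let $\mathbf Q$ be its restriction to the zero section of $\mathfrak B$.

**Step 2: deforming the identities.** We use the following rigidity principle. Let $E,E'$ be perfect complexes on a proper flat Deligne–Mumford stack over $R$. Suppose that $E_0\cong E'_0$ and $\mathrm{Ext}^1(E_0,E_0)=0$. Then $E\cong E'$.

Indeed, base change and Nakayama's lemma give $\mathrm{Ext}^1(E,E')=0$, so the isomorphism lifts to a morphism. Its cone vanishes on the closed fibre, and hence vanishes by properness.

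Apply this on $[\mathfrak X^4/G]$, using (4) and Lemma 2. We obtain an equivariant isomorphism
$$\mathrm{pr}_*(\mathbf P_{12}\otimes\mathbf P_{34}^\vee)\cong\mathbf Q_{13}\otimes\mathbf Q_{42}[-2d].\tag{6}$$
The tensor product on the left has weight zero along $\mathfrak B$, so it descends to $\mathfrak X^4\times_R\mathcal B_R$.

Next, the $\mu_r$-torsor of isomorphisms on $\mathfrak X\times_{\mathcal X_R}\mathfrak X$ defines an $r$-torsion line bundle of weights $(1,-1)$. Its pushforward to $\mathfrak X\times_R\mathfrak X$ is the twisted diagonal, which has Mukai vector $[\Delta]$. By (2), it agrees with $\mathbf Q^W$ on the closed fibre. Since $HH^1(K)=0$, the rigidity principle identifies the two over $R$.

Now pass to an algebraic closure $\Omega$ of $\mathbb C((t))$. Rational Chow groups of our gerbes agree with those of the underlying varieties [Vi]. Chern characters and Riemann–Roch for representable projective morphisms apply as usual [EG]. Put
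$$\mathbf k_g=v(\mathrm{Tr}(g\mid\mathbf Q_\Omega))\in\mathrm{CH}^*(X_\Omega\times X_\Omega).$$
We have just shown that
$$\Delta_{X_\Omega}=\frac1{|W|}\sum_{g\in W}\mathbf k_g.\tag{7}$$

**Step 3: the fixed point formula.** Fix $g\in W$, and use complex coefficients. Every connected component $F$ of $B_\Omega^g$ is a translate of an abelian subvariety. Its conormal bundle is trivial, and $g$ acts on it by a constant matrix without eigenvalue $1$. Let $c_F\ne0$ be the determinant of $1-g$ on this bundle.

The localization theorem [Th] gives $1=\sum_Fc_F^{-1}[\mathcal O_F]$ in the $\langle g\rangle$-equivariant $K$-theory of $B_\Omega$, localized at $g$. Pull this identity back to $\mathfrak X_\Omega^4\times B_\Omega$. The projection formula and (6) give
$$\mathrm{Tr}(g\mid\mathbf Q)_{13}\,\mathrm{Tr}(g\mid\mathbf Q)_{42}
=\sum_Fc_F^{-1}\,\mathrm{pr}_*\mathrm{Tr}\big(g\mid(\mathbf P_{12}\otimes\mathbf P_{34}^\vee)|_F\big).\tag{8}$$

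Over $F$, the stabilizers of $[\mathfrak B_\Omega/\langle g\rangle]$ are central extensions of $\langle g\rangle$ by $\mu_2$, so they are abelian. The lifts of $g$ therefore form an étale double cover $\widetilde F\to F$. Over $\widetilde F$ there is a tautological lift $\tilde g$, and the trace on the right of (8) becomes
$$\mathrm{Tr}(\tilde g\mid\mathbf P_{12})\cdot\mathrm{Tr}(\tilde g\mid\mathbf P_{34}^\vee).$$
The first factor involves only $x_1,x_2$ and $\widetilde F$. The second involves only $x_3,x_4$ and $\widetilde F$.

Put $F_g=\coprod_F\widetilde F$, and apply Riemann–Roch to (8), noting that $\mathrm{td}(F)=1$. We obtain an equality of Chow correspondences
$$\mathbf k_g\otimes\mathbf k_g^t=q\circ p,\tag{9}$$
where $p$ goes from $X_\Omega^2$ to $F_g$, and $q$ goes back. Explicitly, $p$ and $q$ are the Mukai vectors of the two traces, with a factor $(2c_F)^{-1}$ absorbed in $q$.

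Each component of $F_g$ is isogenous to an abelian subvariety of $B_\Omega$. So (9) factors through $B_\Omega$.

**Step 4: removing the second tensor factor.** Let $x\in X_\Omega$ be a point, and put $u=\mathbf k_g(x)$ and $u'=\mathbf k_g^t(x)$.

Smooth proper base change identifies the étale cohomology of $X_\Omega$ with that of $K$. Under this identification, $\mathbf k_g$ acts as $e^{-b}k_ge^b$. By nondegeneracy and (5),
$$q\,p(u\times u')=z_g^2\,(u\times u')\ne0\quad\text{in cohomology}.$$
Thus the cycle $p(u\times u')$ on $F_g$ is homologically nontrivial.

Homological and numerical equivalence agree on abelian varieties in characteristic zero [Lie]. So there is a cycle $c$ on $F_g$ with $\int c\cdot p(u\times u')\ne0$. By the projection formula, this number equals $\int a\cdot u$ for an algebraic cycle $a$ on $X_\Omega$.

Multiply the kernel of (9) by $a$ in the variable $x_2$ and by $x$ in the variable $x_4$, and integrate out these two variables. The left side becomes
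$$\Big(\int a\cdot\mathbf k_g(x)\Big)\,\mathbf k_g,$$
which is a nonzero multiple of $\mathbf k_g$. The right side still factors through $B_\Omega$. Hence every $\mathbf k_g$ factors through $B_\Omega$. By (7), so does $\Delta_{X_\Omega}$.

**Step 5: specialization.** This relation is defined over a finitely generated $\mathbb C(S)$-subalgebra of $\Omega$. Specializing at a suitable closed point gives such a relation over a finite extension of $\mathbb C(S)$. Let $S'\to S$ be the normalization in that extension. Specialization of Chow groups at a point of $S'$ above $s$ commutes with composition of correspondences [Fu, §20.3]. It therefore factors $\Delta_{X_s}$ through $B_s$. ∎

## 5. Spin symmetry

We now give a way to verify the Hodge condition in Proposition 3.

Choose a basis $e_j$ of $H^1(N)$, with dual contractions $\partial_j$. Let $V_N\subset\mathrm{End}\,H^*(N)$ be spanned by the operators $e_j\wedge$ and $\partial_j$. The anticommutator is a nondegenerate symmetric form on $V_N$. The commutators span $\mathfrak{so}(V_N)$, which is the Lie algebra generated by the Lefschetz triples of $N$ [LL, §3].

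As a quadratic $W$-module,
$$V_N=V\otimes L_{\mathbb Q},\qquad V=H^1(A)\oplus H^1(A)^*.$$
Since $L_{\mathbb C}$ is an irreducible orthogonal representation,
$$\mathfrak n:=\mathfrak{so}(V_N)^W=\mathfrak{so}(V).$$
This Lie algebra is absolutely simple of dimension 28, and $I_N\in\mathfrak n_{\mathbb R}$.

The eigenvalues of $I_N$ on $V$ are $\pm i$. We use superscripts $-,0,+$ for the eigenspaces of $\mathrm{ad}\,I$ with eigenvalues $-2i,0,2i$. The spaces $\mathfrak n^\pm$ have dimension six and together generate $\mathfrak n_{\mathbb C}$. The $(-i)$-eigenspace in $V_N\otimes\mathbb C$ is $HT^1(N)$, and $HT^2(N)=\wedge^2HT^1(N)$. Hence
$$\mathfrak n^-=HT^2(N)^W.$$

Call an injective Lie algebra homomorphism $j:\mathfrak n\to\mathfrak g$ *compatible* if
$$f\,j(\eta)=\eta f,\qquad j(\eta)f^\dagger=f^\dagger\eta\quad(\eta\in\mathfrak n),\qquad j(I_N)=I_K.$$

**Lemma 4.** *There is an action of $\mathfrak n$ on $H^*(B)$ by derivations, commuting with $W$, such that $H^1(B)\cong V\otimes L_{\mathbb Q}$ and $I_N$ acts as $I_B$. It has the following property.*

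*Let $j$ be compatible and let $b\in\mathrm{NS}(K)_{\mathbb Q}$. Let $\mathfrak s\subset\mathfrak{so}(H^2(K))$ be a subalgebra with $I_K\in\mathfrak s_{\mathbb R}$ and $e^b\mathfrak se^{-b}\subset j(\mathfrak n)$. Let $\mathfrak s$ act on $H^*(B)$ through*
$$\varrho(\xi)=j^{-1}(e^b\xi e^{-b}).$$
*Then $\varrho(I_K)=I_N$, and $\kappa_b$ is $\mathfrak s$-invariant.*

*Proof.* On $B\times N$, pullback by $(a,y,z)\mapsto z+a$ sends $e_j$ to $e_j+a_j$. Write $c_1(\mathcal P(z,y))=\sum e_jy_j$. Then the $a_j,y_j$ form a basis of $H^1(B)$, and $\varpi=\sum a_jy_j$.

Put $D=\sum a_j\partial_j$ and $E=\sum e_jy_j$. By Taylor's formula, the pullback is $\exp D$. Multiplication by $\mathrm{ch}\,\mathcal P(z,y)$ is $\exp E$. Since $[D,E]=\varpi$ commutes with both $D$ and $E$,
$$\exp(\varpi/2)\exp(E)\exp(D)=\exp(D+E).$$

The tensor $D+E\in H^1(B)\otimes V_N$ is nondegenerate and $W$-invariant. It is killed by $I_B\otimes1+1\otimes\mathrm{ad}\,I_N$. Use it to identify $H^1(B)$ with $V_N^*$, and extend the resulting action of $\mathfrak n$ by derivations. This action has the properties in the first assertion, and $\exp(D+E)$ is $\mathfrak n$-invariant.

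By the definition of $P$, the class $\kappa_b\sqrt{\mathrm{td}(K\times K)}$ is the kernel of
$$(1\otimes e^{-b}f^\dagger)\circ\exp(D+E)\circ fe^b:\ H^*(K)\to H^*(B)\otimes H^*(K).$$
Each of the three maps is $\mathfrak s$-equivariant. Since $\mathfrak s$ preserves the Poincaré pairing and the Todd class, $\kappa_b$ is invariant. Finally, $I_K$ commutes with $e^b$, so $\varrho(I_K)=I_N$. ∎

## 6. Proof of Theorem A

In this section $n\ge3$.

**Lemma 5.** *There is a nondegenerate admissible equivalence.*

*Proof.* Let $\mathcal F:D^b_W(N)\to D^b_W(\widehat N)$ be Mukai's transform. Let $\mathcal L$ be a $G$-linearized ample line bundle on $\widehat N$, and put
$$\Phi=\Psi_0^{-1}\mathcal F^{-1}(\mathcal L\otimes-)\mathcal F\Psi_0.$$
For general $x\in K$, the sheaf $\Psi_0(\mathcal O_x)$ is the structure sheaf of a free orbit. Hence $\Phi(\mathcal O_x)$ has rank $\pm n!\,\chi(\mathcal L)\ne0$.

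Let $M$ be an $\iota$-linearized ample line bundle on $K$. We show that the admissible equivalence
$$\Psi=\Psi_0\circ(M^k\otimes-)\circ\Phi$$
is nondegenerate for $k\gg0$.

Let $g\in W$ have $l$ cycles. Let $F$ be the identity component of $N^g$, and let $y\in F$ be general. Then $y$ has exactly $l$ distinct coordinates. In equivariant $K$-theory, put
$$E_1=\theta_g\cdot[\mathcal O_{Wy}],\qquad E_2=[\mathrm{Ind}_{\langle g\rangle}^W\mathcal O_F].$$
Frobenius reciprocity and the Koszul resolution give
$$\chi_W(E_2,E_1)=\frac{|Wy\cap F|}{|\langle g\rangle|}\sum_{h\in\langle g\rangle}\theta_g(h)\det\big(1-h\mid L_{\mathbb Q}/L_{\mathbb Q}^g\big)^2>0.\tag{10}$$
Indeed, every term is nonnegative and the term $h=g$ is positive.

The fibre $Z$ of $K\to N/W$ over $y$ is a product of punctual Hilbert schemes. By Briançon's theorem, it is irreducible of dimension $n-l$. By (F1),
$$\mathrm{ch}(\Psi_0^{-1}E_1)=c\,[Z]+\text{terms of higher codimension}$$
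for some $c\in\mathbb Q$.

The class $\Psi_0^{-1}E_2$ is supported on the locus of subschemes with at most $l$ distinct points. That locus has dimension at most $2(l-1)+(n-l)=d-(n-l)$. If $c=0$, Riemann–Roch would give $\chi_W(E_2,E_1)=0$ for dimension reasons. This contradicts (10), so $c\ne0$.

It follows that
$$\chi_W(E_1,\Psi\mathcal O_x)=\chi(\Psi_0^{-1}E_1,\,M^k\otimes\Phi\mathcal O_x)$$
is a nonzero polynomial in $k$. Its coefficient of $k^{n-l}$ is a nonzero multiple of $c\cdot\mathrm{rk}(\Phi\mathcal O_x)\cdot(M^{n-l}\cdot Z)$.

Choose $k$ so that these Euler characteristics are nonzero for all $g$. Then $k_g(v(\Psi^{-1}\mathcal O_{Wy}))$ has nonzero rank, so $k_g^t(\mathrm{pt})\ne0$. Since $\theta_g$ is self-dual, we also have $\chi_W(\mathcal O_{Wy},\theta_g\Psi\mathcal O_x)\ne0$. Thus $k_g(\mathrm{pt})\ne0$. ∎

**Lemma 6.** *For nondegenerate $\Psi$, there are a compatible $j$ and a class $b\in\mathrm{NS}(K)_{\mathbb Q}$ such that $e^b\,\mathfrak{so}(H^2(K))\,e^{-b}\subset j(\mathfrak n)$.*

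*Proof.* Consider the rational Lie algebra
$$\mathfrak p=\{(\xi,\eta)\in\mathfrak g\oplus\mathfrak n:\ f\xi=\eta f\}.$$
Its real form contains $(I_K,I_N)$, so $\mathfrak p_{\mathbb C}=\mathfrak p^-\oplus\mathfrak p^0\oplus\mathfrak p^+$.

*The projection $\mathfrak p\to\mathfrak n$ is surjective.* By the proof of Lemma 1, $\chi_U(HH^2(N)^W)\subset\chi_U(HH^2(K))$. Apply (F2a) on $K\times N$, and move the contraction on $K$ across the Poincaré pairing. This shows that for every $\eta\in\mathfrak n^-$ there is $\xi\in HT^2(K)=\mathfrak g^-$ with $f\xi=\eta f$. By conjugation, the image of $\mathfrak p_{\mathbb C}$ also contains $\mathfrak n^+$. These two spaces generate $\mathfrak n_{\mathbb C}$.

*Both projections are injective on $\mathfrak p^-$.* If $0\ne\xi\in HT^2(K)$, then $\xi H^*(K,\mathbb C)$ contains $H^{0,d}(K)$, by the Frobenius property. So $f\xi\ne0$ by (1). If $0\ne\eta\in HT^2(N)$, then $\eta$ does not kill the volume form. So $\eta f\ne0$, again by (1).

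*The projection $\mathfrak p\to\mathfrak n$ is injective.* By the preceding paragraph and conjugation, its complexified kernel lies in
$$\mathfrak g^0=\mathbb CI_K\oplus\mathfrak{so}(\widetilde H^0),$$
where $\widetilde H^0=\ker(I_K\mid\widetilde H_{\mathbb C})$ has dimension seven.

Let $\omega$ be the symplectic form of $K$. Then $\mathfrak g^-=\bar\omega\wedge\widetilde H^0$, and the image of $\mathfrak p^-$ in it is $\bar\omega\wedge H'$ for a six-dimensional subspace $H'$.

Let $cI_K+\xi_0$ lie in the kernel. The kernel is an ideal contained in degree zero, so this element commutes with $\bar\omega\wedge H'$. Hence $\xi_0$ acts on $H'$ as the scalar $2ic$. The space $H'$ is not totally isotropic and $\xi_0$ is skew, so $c=0$. Then $\xi_0$ is skew of rank at most one, and therefore vanishes.

Thus $\mathfrak p$ is the graph of a homomorphism $j:\mathfrak n\to\mathfrak g$ with $j(I_N)=I_K$. It is injective because $\mathfrak n$ is simple.

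Lefschetz operators and degree operators are skew for the Mukai pairing, and hence so are their $\mathfrak{sl}_2$-partners. Taking adjoints in $fj(\eta)=\eta f$ therefore gives $j(\eta)f^\dagger=f^\dagger\eta$. So $j$ is compatible.

*The class $b$.* A faithful nine-dimensional representation of $\mathfrak{so}_8$ is the sum of an irreducible eight-dimensional representation and a trivial one. Thus $j(\mathfrak n)$ kills a rational non-isotropic vector
$$\delta=r\alpha+x+s\beta\in\widetilde H.$$
By dimension, $j(\mathfrak n)$ is the full stabilizer of $\delta$. Since $I_K\delta=0$, we have $x\in\mathrm{NS}(K)_{\mathbb Q}$.

Suppose that $r=0$. Then cup product with $\bar\omega$ kills $\delta$, so it belongs to $j(\mathfrak n)_{\mathbb C}$ and preserves $\mathrm{im}\,f^\dagger$. By (1), this image contains $\omega^{n-1}$. It would therefore contain $\omega^{n-1}\bar\omega^{n-1}$, and hence the point class. By (5), $k_g(\mathrm{pt})=0$ for $g\ne1$, contradicting nondegeneracy.

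So $r\ne0$. Put $b=x/r$. Then $e^{-b}\delta\in\mathbb Q\alpha+\mathbb Q\beta$, and this plane is killed by $\mathfrak{so}(H^2(K))$. ∎

We need a Kummer point in every *polarized* deformation class.

**Lemma 7.** *Let $X$ be projective of generalized Kummer type, of dimension $2n-2$. There is a smooth projective family over a smooth connected curve whose fibres include $X$ and the generalized Kummer variety $K$ of some abelian surface.*

*Proof.* Transport a primitive ample class of $X$ to a class $h$ in the lattice
$$H^2(A_0,\mathbb Z)\oplus\mathbb Z\epsilon,\qquad(\epsilon,\epsilon)=-2n,$$
of the generalized Kummer variety of an abelian surface $A_0$. Here $2\epsilon$ is the exceptional class.

Write $h=a\vartheta_0-c_0\epsilon$ with $a>0$ and $\vartheta_0$ primitive. In $H^2(A_0,\mathbb Z)\cong\mathbb U^3$, choose an isotropic vector $e$ with $(\vartheta_0,e)=-1$. The Eichler transvection
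$$T(x)=x+(x,e)\epsilon-(x,\epsilon)e+n(x,e)e$$
satisfies
$$T^kh=a\vartheta_0-(2nc_0k+nak^2)e-(c_0+ak)\epsilon.$$

The monodromy group has finite index in the orthogonal group [Ma2]. Take $k$ large and sufficiently divisible. We may then assume that $h=a\vartheta-c\epsilon$, where $a$ and $(h,h)=2w$ are fixed and $c$ is as large as we wish. The class $\vartheta$ is integral, and it is primitive because $(\vartheta,e)=-1$.

Since $(\vartheta,\vartheta)>0$, we can deform the complex structure of $A_0$ to an abelian surface $A$ with $\mathrm{NS}(A)=\mathbb Z\vartheta$ and $\vartheta$ ample. We claim that $h$ is ample on its generalized Kummer variety $K$ for $c\gg0$.

The class $\vartheta-t\epsilon$ is ample for small $t>0$. The walls of the ample cone inside the positive cone are orthogonal to integral $(1,1)$-classes $D$ with $-C\le(D,D)<0$, where $C$ depends only on $n$ [Mo, AV].

If $h$ is not ample, then some such $D=x\vartheta-y\epsilon$ is orthogonal to $\vartheta-t\epsilon$ with $0<t\le c/a$. We may take $x,y>0$. Using $a^2(\vartheta,\vartheta)/2=w+nc^2$, we get
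$$x(w+nc^2)\le nayc.$$
The integer $z=ay-xc$ thus satisfies $xw\le ncz$. In particular $z\ge1$, and
$$\tfrac12a^2(D,D)=x^2w-2nxcz-nz^2\le-nxcz\le-nc.$$
For large $c$, this contradicts $(D,D)\ge-C$.

By [Ma1, Corollary 7.4], a parallel transport operator carrying one ample class to another is a polarized parallel transport operator. After embedding by a large multiple of the polarization, $X$ and $K$ therefore lie in one connected component of the hyperkähler locus of a Hilbert scheme. This locus is smooth, because polarized deformations are unobstructed. Join the two points by an irreducible curve and normalize it. ∎

**Proof of Theorem A.** Take the family $\mathcal X\to S$ of Lemma 7, with $X_0=K$. The involution $\iota$ acts trivially on $H^2(K)$. By local Torelli, it acts fibrewise on the universal deformation of $K$. Hence it extends over $\widehat{\mathcal O}_{S,0}$.

Choose $\Psi$, $j$ and $b$ by Lemmas 5 and 6. Apply Lemma 4 with $\mathfrak s=\mathfrak{so}(H^2(K))$, a form of $\mathfrak{so}_7$.

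Both $V$ and $H^3(K)$ are eight-dimensional $\mathfrak s$-modules on which $I_K$ has eigenvalues $\pm i$. Both are therefore forms of the spin representation. Being isomorphic over $\mathbb C$, they are isomorphic over $\mathbb Q$. We obtain an $\mathfrak s$- and $W$-equivariant isomorphism of Hodge structures
$$H^1(B)\cong H^3(K)(1)\otimes L.$$

After replacing $S$ by a finite étale cover, monodromy preserves the lattice $H^1(B,\mathbb Z)$ in the right side. The polarizable weight-one variation $H^3(X_s)(1)\otimes L$ then defines an abelian scheme $\mathcal B\to S$ with a $W$-action [De1, 4.4.3]. Its fibre at $0$ is $B$, and $B_s$ is isogenous to $J^3(X_s)^{n-1}$.

For $s$ near $0$, the operator $I$ of $X_s\times X_s\times B_s$ is, by construction, the action of $I_{X_s}\in\mathfrak s_{\mathbb R}$. It kills $\kappa_b$ by Lemma 4. So $\kappa_b$ remains a sum of Hodge classes. Proposition 3, applied to the fibre $X$, proves the theorem. ∎

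## 7. Proof of Theorem B

Take $n=2$. Multiplying $m_2$ by a square, assume that $m_2\ge4$. Let $A$ have a polarization $\vartheta$ with $\vartheta^2=2m_1$. Let $E_1,\dots,E_{16}$ be the exceptional curves of the Kummer surface $K$. Here $G$ acts through $W$, so every equivalence $D^b(K)\to D^b_W(A)$ is admissible.

**The homomorphism $j$.** We have $ff^\dagger=2$ on $H^{\mathrm{ev}}(A)$. Thus $\Pi=\ker f$ has dimension 16, and $\mathrm{im}\,f^\dagger=\Pi^\perp$. The half-spin action identifies $\mathfrak n$ with $\mathfrak{so}(H^{\mathrm{ev}}(A))$, by simplicity and dimension. Hence
$$j(\eta)=\tfrac12f^\dagger\eta f$$
is compatible and has image $\mathfrak{so}(\Pi^\perp)$. The correspondences $k_1$ and $k_{-1}$ are twice the orthogonal projections onto $\Pi^\perp$ and $\Pi$.

**The equivalence.** Under $\Psi_0$, the two equivariant skyscraper sheaves at the $i$-th two-torsion point correspond, up to shift, to line bundles on $E_i$. Their Mukai vectors sum to $(0,0,1)$, and their difference lies in $\ker f$. So for $\Psi_0$, the space $\Pi$ is spanned by vectors $(0,2E_i,o_i)$ with $o_i$ odd.

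Twisting by line bundles $\mathcal O(\sum a_iE_i)$ changes the $o_i$ by arbitrary multiples of four. We can thus arrange $o_1\in\{1,3\}$ and $o_2\in\{-1,-3\}$, while the other $|o_i|$ are arbitrary odd positive integers. The numbers $(o_i^2-1)/8$ are triangular. By Gauss's theorem on sums of three triangular numbers, we can also arrange
$$\sum_io_i^2=8m_2.$$

Precompose the resulting equivalence with the spherical twist in $\mathcal O_K$, which acts by $(r,x,s)\mapsto(-s,x,-r)$. For the new equivalence $\Psi$,
$$\Pi=\mathrm{span}\{(-o_i,2E_i,0)\}.$$
This space is negative definite. The point class is isotropic and is not orthogonal to $\Pi$, so both of its projections are nonzero. The projections are self-adjoint for the Mukai pairing. Hence $\Psi$ is nondegenerate.

**The family.** Put
$$\gamma=\sum_io_iE_i,\qquad b=-\frac{\gamma}{4m_2},\qquad T=\vartheta^\perp\oplus\mathbb Q\gamma\subset H^2(K).$$
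Here $\vartheta^\perp$ is taken in the image of $H^2(A)$, whose form is scaled by two. Since $\gamma^2=-16m_2$,
$$T\cong(\mathbb U^2\oplus\langle-m_1,-m_2\rangle)_{\mathbb Q}.$$

The degree-two part of $e^{-b}(-o_i,2E_i,0)$ is $2E_i+o_ib$. It is orthogonal to $T$, because $(b,\gamma)=4$ and $(2E_i,\gamma)=-4o_i$. Thus Lemma 4 applies with $\mathfrak s=\mathfrak{so}(T)$.

The $o_i$ take both signs, so there are small positive rational numbers $t_i$ with $\sum t_io_i=0$. The class $\vartheta-\sum t_iE_i$ is ample and orthogonal to $T$. Hence $K$ belongs to a smooth projective family over a smooth connected base, in which $T^\perp$ stays algebraic and whose local period map to the period domain of $T$ is open.

On the $\mathfrak s$-module $H^1(B)$, the eigenvalues of $I_K$ are $\pm i$. Its complex irreducible constituents are therefore half-spin representations. So $H^1(B)$ is a summand of a sum of copies of the even Clifford algebra $C^+(T)$.

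After a finite étale base change, the Kuga–Satake construction in families [De2] thus extends $B$ to an abelian scheme with $I_{B_s}=\varrho(I_{X_s})$. The group $W$ acts on it by $\pm1$, and $\iota$ acts trivially on the family of surfaces. By Lemma 4, $\kappa_b$ remains a sum of Hodge classes. Restrict to curves through the Kummer point and apply Proposition 3. Every fibre $X_s$ has abelian Chow motive.

**Conclusion.** Let $Y$ be as in the theorem. The embedding $T(Y)_{\mathbb Q}\hookrightarrow T$ defines a point of the period domain of $T$. The group $O(T)(\mathbb Q)$ is dense in $O(T)(\mathbb R)$, which acts transitively on that domain. After changing the embedding, this point is the period of some fibre $X_s$.

Then $T(Y)_{\mathbb Q}$ and $T(X_s)_{\mathbb Q}$ are Hodge isometric. By Witt's theorem, so are $H^2(Y,\mathbb Q)$ and $H^2(X_s,\mathbb Q)$. Huybrechts proved that this implies $\mathfrak h(Y)\cong\mathfrak h(X_s)$ [Huy].

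Finally, suppose that $Y$ has Picard number at least 17. Add negative lines to $T(Y)_{\mathbb Q}$ to obtain a form of signature $(2,3)$. By Meyer's theorem, this form is isotropic. So it is $\mathbb U\oplus\langle m_0,-m_1,-m_2\rangle$ with positive integers $m_i$. Adding $\langle-m_0\rangle$ gives the required embedding. ∎

## 8. Proof of Corollary C

Let $\mathcal C$ be the category of summands of finite sums of Tate twists of motives of powers of $J$. By Theorem A, $\mathfrak h(X)\in\mathcal C$.

The fourfold $J$ is of Weil type with discriminant one [OG, Ma2]. Floccari proved the Hodge conjecture for all powers of such fourfolds [Fl, Theorem 1.3]. Hence the Hodge realization of $\mathcal C$ is full. By Kimura's nilpotence theorem [Ki], isomorphisms, split injections and systems of orthogonal idempotents lift from Hodge structures to $\mathcal C$.

**(1)** Objects of $\mathcal C$ are finite-dimensional, and the Künneth projectors lift.

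**(2)** The isomorphism on $H^3$ shows that the two intermediate Jacobians are isogenous. Both motives thus lie in $\mathcal C$, and the isomorphism of Hodge structures lifts. Derived equivalent hyperkähler varieties have isomorphic rational Hodge structures in each degree [Ta, Theorem D].

**(3)** Let $e$ be the averaging projector of the group generated by the automorphism, and put $M=(X,1-e)$. We claim that $M$ is a summand of $\mathfrak h(Z)(-1)$, where $Z$ is a disjoint union of powers of $J$.

Consider an irreducible $\mathfrak{so}_7$-module of highest weight $(\lambda_1,\lambda_2,\lambda_3)$. The largest value of $p-q$ on it is $2\lambda_1$. The tensor square of the spin module contains the trivial module and the other two fundamental modules. Hence our module occurs in the $l$-th tensor power of the spin module whenever $l\ge2\lambda_1$ and $l\equiv2\lambda_1\pmod2$. We apply this to $\mathfrak{so}(H^2(X))$, whose spin module is $H^3(X)(1)\cong H^1(J)$.

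Let $\Sigma^*\subset H^*(X)$ be the subalgebra generated by $H^2(X)$. Let $\Sigma^*_{\mathrm{tr}}$ be the subalgebra generated by its transcendental part. For $k\ge2$:

* Since $H^{k,0}\subset\Sigma^k_{\mathbb C}$, the Hodge structure $H^k(X)/\Sigma^k$ embeds in a sum of copies of $H^1(J)^{\otimes(k-2)}(-1)$.
* The same holds for $\Sigma^k/\Sigma^k_{\mathrm{tr}}$, which is a quotient of $\mathrm{NS}(X)\otimes H^{k-2}(X)$.

A symplectic automorphism acts trivially on $\Sigma^*_{\mathrm{tr}}$. So $H^k(M)$ is a quotient of $H^k(X)/\Sigma^k_{\mathrm{tr}}$, and it vanishes for $k<2$. Semisimplicity of polarizable Hodge structures and the lifting property prove the claim.

Thus $1-e=q\circ p$ with $q\in\mathrm{CH}^{\dim Z+1}(Z\times X)$, componentwise on $Z$. The transpose $q^t$ sends zero-cycles on $X$ to $\mathrm{CH}^{\dim Z+1}(Z)=0$. Since $1-e$ equals its transpose, it kills $\mathrm{CH}_0(X)_{\mathbb Q}$. The integral group $\mathrm{CH}_0(X)$ is torsion-free by Roitman's theorem, so the assertion also holds integrally. ∎
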